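# An Effros–Handelman–Shen theorem for the Cuntz semigroup in stable rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the range of the Cuntz semigroup on separable, unital, nowhere scattered C\*-algebras of stable rank one, with no restriction on the ideal lattice or on perforation. The answer consists of the previously known axioms together with one new lifting property, which we show to be independent of them.

## 1. Introduction

The Effros–Handelman–Shen theorem [EHS80] describes the ordered $K_0$-groups of AF-algebras by order-theoretic axioms. The corresponding *range problem* for the Cuntz semigroup asks which Cu-semigroups, in the sense of [CEI08], come from the C\*-algebras of a given class. Vilalta answered it for AI-algebras through a Shen-type factorization criterion [Vil21a], and for unital commutative AI-algebras in [Vil21b]. Moodie and Robert treated the cones of traces of AF-algebras [MR20]. These results depend on explicit families of building blocks.

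We consider algebras of stable rank one. If $A$ is separable and has stable rank one, then $\mathrm{Cu}(A)$ satisfies (O5) and weak cancellation [RW10], and it is inf-semilattice ordered [APRT22]. If $A$ is also *nowhere scattered*, meaning that no quotient has a nonzero elementary ideal, then $\mathrm{Cu}(A)$ is $(2,\omega)$-divisible [APRT22, TV23]. One would like to know whether this list is complete. No building blocks are available, and the order can be strongly perforated even for simple algebras of real rank zero [RR26]. See [ABCPV26] for the realization problem in real rank zero.

We show that exactly one axiom is missing. For a compact full element $u\in S$, let $S^\sim$ consist of the formal differences $x-nu$. The new axiom, *thin lifts*, asks that an element of $S^\sim$ which is invertible modulo the ideal generated by $t$ be congruent to one which is invertible up to $t$ itself (Definition 3.1).

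**Theorem A (8.1).** *Let $S$ be a Cu-semigroup and $0\ne u\in S$. There is a separable, unital, nowhere scattered C\*-algebra $A$ of stable rank one with $(\mathrm{Cu}(A),[1])\cong(S,u)$ if and only if:*

1. *$S$ is countably based, and $u$ is compact and full;*
2. *$S$ satisfies (O5) and weak cancellation;*
3. *$S$ is inf-semilattice ordered;*
4. *$S$ is $(2,\omega)$-divisible;*
5. *$S$ has thin lifts.*

The primitive ideal space may be connected, infinite-dimensional or non-Hausdorff, and no comparison property is assumed. Condition (5) is vacuous when $S$ is simple, but it matters as soon as there is one nontrivial ideal.

**Theorem B (3.2, 3.3).** *The Cuntz semigroup of every unital C\*-algebra of stable rank one has thin lifts. There is a Cu-semigroup with a single nontrivial ideal which satisfies (1)–(4) and is not the Cuntz semigroup of any C\*-algebra of stable rank one.*

To realize $S$, we decide one at a time the norms and the Cuntz classes of polynomials in free generators. Three things have to be controlled.

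- *Order.* New generators must not create new inequalities. This follows from a separation argument for amalgamated free products (Section 5), in the spirit of Bergman's coproduct theorems [Ber74]; compare [RV98].
- *Values.* The class of a polynomial must be approximated by elements of $S$, compatibly with the inequalities satisfied by all its multiples. Thin lifts are used here (Sections 3 and 4).
- *Continuity.* No quotient may acquire a projection that $S$ cannot account for. We prevent this by inserting small copies of homotopies of representations, using ideas from [Voi91] and [AAP86] (Sections 6 and 7).

We do not treat non-unital algebras or algebras with elementary ideal-quotients, and we do not claim that our algebras are nuclear.

## 2. Preliminaries

**2.1.** We follow [APT18] for Cu-semigroups. We use (O5) in the following form, which is equivalent to the usual one under weak cancellation: if $x'\ll x\le z$, then $x'+c\le z\le x+c$ for some $c$. *Weak cancellation* means that $x+z\ll y+z$ implies $x\ll y$. A Cu-semigroup is *inf-semilattice ordered* if binary infima exist and addition distributes over them. It is *$(2,\omega)$-divisible* if for $x'\ll x$ there is $y$ with $2y\le x$ and $x'\le\infty y$. A C\*-algebra of stable rank one is nowhere scattered exactly when its Cuntz semigroup is $(2,\omega)$-divisible [TV23].

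Unless stated otherwise, $(S,u)$ satisfies (1)–(4) of Theorem A.

**2.2.** Since $u$ is cancellable, $S$ embeds in $S^\sim=\{x-nu:x\in S,\ n\in\mathbb N\}$ as the set of positive elements. Suprema, infima and $\ll$ extend to $S^\sim$, and $0$ is compact. Thus an inequality $0\le\sum a_i$ is *open*: it survives when each $a_i$ is replaced by a large enough $a_i'\ll a_i$. Adding a multiple of $u$ and applying (O5), we get:

$$\text{if } a'\ll a \text{ in } S^\sim,\text{ there is } c\in S^\sim \text{ with } a'+c\le0\le a+c.\tag{2.1}$$

**2.3.** The ideals of $S$ correspond to its idempotents. These form a continuous frame under $+$ and $\wedge$, and hence the lattice of open sets of a locally compact sober space $X$ [GHK+03, V-5]. The space $X$ is compact. Write $\omega_U$ for the idempotent of an open set $U$, and $\omega_x$ for the prime idempotent given by $x\in X$. For $y\in S$ put $\operatorname{supp}y=\{x:y\not\le\omega_x\}$. Supports turn sums into unions and infima into intersections.

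We write $U\Subset V$ if a compact set lies between $U$ and $V$. We have $U\Subset\operatorname{supp}y$ exactly when $U\subset\operatorname{supp}y'$ for some $y'\ll y$. By divisibility,

$$\text{if } U\Subset\operatorname{supp}y \text{ and } N\ge1,\text{ there is } v\in S \text{ with } Nv\le y \text{ and } U\Subset\operatorname{supp}v.\tag{2.2}$$

We say that $a\le b$ *at* $x$ if $a\le b+\omega_x$. Then

$$a\le b+\omega_U\iff a\le b\text{ at every }x\notin U.\tag{2.3}$$

Indeed, by (2.1) we may assume $a=0$. An idempotent $\omega\ge\omega_U$ that is maximal with $0\not\le b+\omega$ is prime, because addition distributes over infima.

The next lemma is due to Fu [Fu26, Proposition 3.3]. We recall the proof.

**Lemma 2.4.** *Let $r'\ll r\le\infty t$ in $S$ and $n\ge1$. There are $s'\ll s$ in $S$ with $s\le s'+t$, $ns\le r$ and $r'\le ns+nt$.*

*Proof.* We may assume $r\le Nt$. By induction on $N$, we find an eventually zero sequence $t=z_0\gg z_1\gg\cdots$ with $\sum_{i\ge1}z_i\le r$ and $r'\le\sum_{i\ge0}z_i$. For $N=1$ take $z_1=0$. Otherwise let $r'\ll r''\ll r$. As $r\le N(r\wedge t)$, there is $z_1\ll r\wedge t$ with $r''\le Nz_1$. Choose $w$ with $z_1+w\le r\le t+w$, and put $v=w\wedge(N-1)z_1$. Then $r''\le t+v$, so $r'\le t+v'$ for some $v'\ll v$. Apply the induction hypothesis to $v'\ll v\le(N-1)z_1$.

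Now take $s=\sum_{j\ge1}z_{jn}$ and $s'=\sum_{j\ge2}z_{jn}$. ∎

## 3. Thin lifts

**Definition 3.1.** Let $t\in S$. An element $a\in S^\sim$ is *invertible modulo $t$* if $a+b+\infty t=\infty t$ for some $b\in S^\sim$. We say that $S$ has *thin lifts* if, for all such $t$ and $a$, there are $e,\bar e\in S^\sim$ with
$$e+\infty t=a+\infty t,\qquad e+\bar e\le0\le e+\bar e+t.$$

**Theorem 3.2.** *If $A$ is a unital C\*-algebra of stable rank one, then $\mathrm{Cu}(A)$ has thin lifts.*

*Proof.* Let $t=[c]$, and let $J\subset A$ be the ideal that it determines. Invertible elements are compact. Adding a multiple of $u=[1]$, we may therefore assume that $a$ is congruent to the class of a projection $p\in M_n(A/J)$. Lift $2p-1$ to a self-adjoint contraction $h$, and put $W_1=-e^{-i\pi h}\in1+M_n(J)$.

The hereditary subalgebra generated by $c$ is full in $J\otimes\mathcal K$ and has stable rank one. Thus every class in $K_1(J)$ is represented by a unitary in its unitization [Rie87]. After enlarging $n$, we get a path of unitaries in $1+M_n(J)$ from $W_1$ to a unitary $V$ with $[|V-1|]\le t$. Choose $W_1,\dots,W_m=V$ along it, with $m$ even and consecutive terms very close.

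We use a version of Berg's technique. Let $H$ be the self-adjoint block tridiagonal matrix with diagonal $d_0,\dots,d_m$ and with $c_j$ in positions $(j-1,j)$ and $(j,j-1)$, where
$$d_j=(-1)^j\operatorname{Im}W_j,\qquad c_j=\big((-1)^j\operatorname{Re}W_j\big)_+\qquad(1\le j\le m),$$
and $d_0=\sin(\pi h')$, with $h'$ the truncation of $h$ to $[-\frac12,\frac12]$. Then $d_0^2+c_1^2=1$ and $d_0c_1+c_1d_1=0$. Further, $d_j^2+c_j^2+c_{j+1}^2\approx1$, $d_{j-1}c_j+c_jd_j\approx0$ and $c_jc_{j+1}\approx0$. Hence $H^2+(0\oplus(\operatorname{Re}V)_-^2)$ is invertible, and
$$[H_+]+[H_-]\le(m+1)nu\le[H_+]+[H_-]+t.$$
Modulo $J$, the matrix $H$ is the direct sum of $2p-1$ and $mn/2$ copies of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Take $e=[H_+]-\frac{mn}2u$ and $\bar e=[H_-]-(\frac{mn}2+n)u$. ∎

**Example 3.3.** Consider the simple cone $\{(0,0),(1,0)\}\cup\{(n,i):n\ge2\}$ in $\mathbb Z\oplus\mathbb Z/2$. By [Weh98], this ordered group order-embeds in a countable simple Riesz group $G$. So $G$ contains elements $t>0$ and $g$ with $2g=0$ and $g\not\le t$.

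The lexicographic product $\mathbb Q\times G$ is a Riesz group. Call the first coordinate the *level*. The upward directed lower subsets containing $0$ form a Cu-semigroup $\Lambda$ satisfying (1)–(3), in which infima are intersections and $u$ is generated by $(1,0)$. Call $I\in\Lambda$ *exceptional* if its levels have a maximum and this maximum is not in $\mathbb Z[\frac13]$. Let $S$ consist of the non-exceptional $I$ and of those with $I+g=I$.

The set $S$ is closed under sums, intersections and increasing unions. A non-exceptional $I$ is an increasing union of principal lower sets with level in $\mathbb Z[\frac13]$. An invariant $I$ is an increasing union of sets $\{y:y\le x,\ y\le x+g\}$ with $x\in I$. So $S$ is a countably based sub-Cu-semigroup of $\Lambda$, closed under infima.

For (O5), let $I'\ll I\le J$, and choose an upper bound $x\in I$ of $I'$. If $J$ is invariant, the complement $J-x$ lies in $S$. The same holds if $I$ is non-exceptional and we take $x$ with level in $\mathbb Z[\frac13]$. If $I$ is invariant, use $(J-x)\cap(J-x+g)$ instead. Divisibility holds because $\mathbb Z[\frac13]$ is dense and $G$ has no atoms. The only nontrivial ideal is generated by $t$.

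Let $a\in S$ have maximal level $\frac12$. It is invertible modulo $t$. If $e,\bar e$ were as in Definition 3.1, then $e$ would be invariant, and so would $e+\bar e$. From $-t\in e+\bar e\le0$ we would get $g\le t$. Thus $S$ does not have thin lifts. Passing to a full corner and using Theorem 3.2, we see that $S$ is not the Cuntz semigroup of a C\*-algebra of stable rank one.

*From now on, $S$ also has thin lifts.* For a fixed $t\in S$, write $a\lesssim b$ if $a\le b+Ct$ for a constant $C$ that depends only on the integers in the statement, and not on elements of $S$. Call a pair $(a,\bar a)$ *thin* if $a+\bar a\le0\lesssim a+\bar a$.

**Lemma 3.4.** *Let $w$ be invertible modulo $t$, and let $w'\ll w$.*

*(i) There is a thin pair $(a,\bar a)$ with $w'\lesssim a\lesssim w$ and $a+\infty t=w+\infty t$.*

*(ii) If $nw\le z\le nw+\infty t$ and $z'\ll z$, there is $v$ with $w'\le v$ and $z'\le nv\lesssim z$.*

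*Proof.* (i) By Lemma 2.4 and (2.1), for $r'\ll r\le\infty t$ in $S$ there is a thin pair $(s,\bar s)$ with $s\ge0$ and $r'\lesssim s\le r$.

Let $(e,\bar e)$ be given by Definition 3.1 for $w$. Then $0\le w+\bar e+r'$ for some $r'\ll\infty t$. Adding to $(e,\bar e)$ the corresponding pair $(\bar s,s)$, we may assume that $r:=w+\bar e+Ct$ satisfies $0\le r\le\infty t$. As $w\lesssim e+r$, there is $r'\ll r$ with $w'\lesssim e+r'$. Take $(s,\bar s)$ for this $r'\ll r$, and put $a=e+s$ and $\bar a=\bar e+\bar s$.

(ii) With $(a,\bar a)$ as in (i), the element $r=z+n\bar a+Ct$ satisfies $0\le r\le\infty t$ and $z\lesssim na+r$. Choose $r'\ll r$ with $z'\lesssim na+r'$. Lemma 2.4 gives $s\ge0$ with $r'\lesssim ns\le r$. Take $v=a+s+C't$. ∎

A finite set $\mathcal S\subset\mathbb Z\times S^\sim$ is *consistent* if $z\ge0$ for every $(0,z)$ in the monoid $\langle\mathcal S\rangle$ that it generates. By Dickson's lemma, this amounts to finitely many open conditions.

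**Proposition 3.5.** *Let $\mathcal S$ be consistent and contain pairs $(1,p)$ and $(-1,q)$ with $p+q\le\omega_U$. Let $U\Subset\operatorname{supp}t$. Then there are $a,b\in S^\sim$ with $0\le a+b\le t$ such that, for $k>0$,*
$$ka+z\ge0\ \text{ if }(k,z)\in\mathcal S,\qquad kb+z\ge0\ \text{ if }(-k,z)\in\mathcal S.$$

*Proof.* By (2.2), it is enough to obtain $a+b\lesssim0$. Put $z_k=\inf\{z:(k,z)\in\langle\mathcal S\rangle\}$. By Dickson's lemma this is a finite infimum, and by distributivity $\mathcal S\cup\{(k,z_k)\}$ is consistent. Note that $0\le z_1+z_{-1}\le\infty t$.

**Claim.** *For $n\ge1$ there is $v$ such that $\mathcal S\cup\{(1,v)\}$ is consistent and $nv\lesssim z_n$. The same holds with the signs reversed.*

For $n=1$ take $v=z_1$. Let $n\ge2$. Choose $z'\ll z_n$ such that $\mathcal S'=\mathcal S\cup\{(n,z')\}$ is consistent, and let $z_k'$ be the infima for $\mathcal S'$. By induction, we can add a pair $(-1,y)$ to $\mathcal S'$ consistently, where $y\le z_{-1}$ and $ky\lesssim z'_{-k}$ for $1\le k<n$.

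Choose $y'\ll y$ with $ny'+z'\ge0$ and $y'+z_1\ge0$. Then choose $w$ with $y'+w\le0\le y+w$, and $w'\ll w$ with $y+w'\ge0$. We have $nw\le z'$ and $w\le z_1\le w+\infty t$. So $w$ is invertible modulo $t$, and $nw\le z_n\le nw+\infty t$. Lemma 3.4 gives $v\ge w'$ with $z'\le nv\lesssim z_n$. After adding $Ct$ to $v$, we also have $kv+z'_{-k}\ge0$ for $0\le k<n$.

If $(-l,z)\in\langle\mathcal S\rangle$ and $l=jn+k$ with $0\le k<n$, then $lv+z\ge kv+(jz'+z)\ge kv+z'_{-k}\ge0$. This proves the claim.

By the claim, we may enlarge $\mathcal S$ so that $kz_{\pm1}\lesssim z$ for each of its original pairs $(\pm k,z)$. Choose $w'\ll z_{-1}$ with $w'+z_1\ge0$, and a thin pair $(a,\bar a)$ with $w'\lesssim a\lesssim z_{-1}$. Then $0\lesssim a+z_1$ and $0\lesssim\bar a+z_{-1}$. The elements $a+Ct$ and $\bar a+Ct$ are as required. ∎

## 4. Valued groups

At each stage of the construction, Cuntz classes will lie in an auxiliary group which is tied to $S$ by finitely many upper bounds. We use freely the following facts from [BG09, Chapter 2]. Intersections, images and preimages of finitely generated submonoids of lattices are finitely generated. The ideals of such a monoid are finitely generated, and so are the submodules of its normalization.

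**Definition 4.1.** Let $\Gamma$ be a preordered abelian group with a positive element, also denoted by $u$. Fix *labels* $\gamma_1,\dots,\gamma_k\in\Gamma$ and *values* $y_1,\dots,y_k\in S^\sim$. For $n\in\mathbb N^k$ put $\gamma(n)=\sum n_i\gamma_i$ and $y(n)=\sum n_iy_i$. Let $M=\{n:\gamma(n)\ge0\}$ be the monoid of *relations*. Write
$$g\lhd a\quad\text{if}\quad g\le\gamma(n)\text{ and }y(n)\le a\text{ for some }n.$$
We call $\Gamma$ a *valued group* if $M$ is finitely generated, $y(M)\ge0$, every element is below some $\gamma(n)$, and $\pm u\lhd\pm u$. An *extension* is a positive homomorphism to another valued group that preserves $u$ and $\lhd$. It need not be injective, and we often omit it from the notation.

The relation $\lhd$ is additive, and $0\le g\lhd a$ implies $a\ge0$. Replacing the values by large enough $y_i'\ll y_i$ gives an extension. We say that $g$ has *lower value* $t\in S$ if $-g\lhd b$ for some $b$ with $b+t\le0$. A *ray* $\theta$ is a positive homomorphism $\mathbb R\to\Gamma$, written $r\mapsto r\theta$.

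**Lemma 4.2.** *In constructing an extension, it suffices that the relations be contained in a finitely generated monoid $M'\subset\mathbb N^k$ with $y(M')\ge0$.*

*Proof.* Preorder $\Gamma\oplus\mathbb Z^k$ by the cone generated by $\Gamma^+$, $M'$ and the elements $e_i-\gamma_i$. Use the basis vectors $e_i$ as labels, with values $y_i$. The monoid of relations is then $M'$. ∎

**Lemma 4.3.** *Each of the following can be achieved in an extension.*

*(i) $g\le0$, provided that $g\lhd0$.*

*(ii) There is $e$ with $0\le e\le g$, $e\lhd v$ and $-e\lhd c$, provided that $g\ge0$, $-g\lhd c$, $v\ge0$ and $v+c\ge0$.*

*(iii) Let $\theta_1,\dots,\theta_N$ be rays with lower values $t_i$, where $N\ge0$. Let $c>0$, $v\in S$ and $U\Subset\operatorname{supp}v\cap\bigcap\operatorname{supp}t_i$. Then there is a ray $\theta\lhd v$ with a lower value $t$, such that $U\Subset\operatorname{supp}t$ and each $c\theta_i-\theta$ is a ray.*

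*Proof.* (i) Let $g\le\gamma(p)$ with $y(p)\le0$, and add $-\gamma(p)$ to the cone. The new relations are the $n$ with $n+lp\in M$ for some $l$.

(ii) Adjoin $e$ freely subject to $0\le e\le g$, and label $\pm e$. Let $-g\le\gamma(q)$ with $y(q)\le c$. A relation $\gamma(n)+(j-l)e\ge0$ implies $n\in M$, and also $n+(l-j)q\in M$ if $l>j$. In both cases $y(n)+jv+lc\ge0$. Apply Lemma 4.2.

(iii) Preorder $\Gamma\oplus\mathbb R\theta$ by requiring that $\theta$ and the $c\theta_i-\theta$ be rays. Let $-\theta_i\le\gamma(q_i)$ with $y(q_i)+t_i\le0$, and let $K\ge N/c$ be an integer. A relation $\gamma(n)+(j-l)\theta\ge0$ implies $n\in M$. If $l>j$, it also implies $Kn+(l-j)q_i\in M$ for some $i$.

These conditions define finitely many finitely generated monoids. For a generator with $l>j$ we have $\operatorname{supp}y(n)\supset\operatorname{supp}t_i$. By (2.2) there are $t\ll t'\le v$ with $U\Subset\operatorname{supp}t$ and $(l-j)t'\le y(n)$ for all such generators. Choose $b$ with $t+b\le0\le t'+b$, and give $\theta,-\theta$ the values $v,b$. ∎

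**Definition 4.4.** For $x\in X$ put $F_x=\{m\in M:y(m)\le\omega_x\}$. This is one of the finitely many faces of $M$. An element $g\in\Gamma$ is

- *null at $x$* if $\pm g\le\gamma(f)$ for some $f\in F_x$;
- *certain at $x$* if $g\le\gamma(p)$ and $-g\le\gamma(q)$ for some $p,q$ with $p+q\in F_x$;
- *visible at $x$* if $-Kg\lhd b$ and $b+t\le\omega_x$ for some $K\ge1$, some $b$, and some $t\in S$ with $x\in\operatorname{supp}t$.

A positive $g$ is null at $x$ exactly when $g\lhd\omega_x$. An element $g$ is certain at $x$ exactly when $g\lhd a$ and $-g\lhd b$ with $a+b\le\omega_x$. So all three notions pass to extensions. The first two depend only on $F_x$, and we also use them for faces. No element is both null and visible at $x$. The certain elements form a group, which is finitely generated modulo the null elements, since $g-\gamma(p)$ is null.

If $p,q$ witness certainty at $x$ and $g\le\gamma(p')$, then $p'+q\in M$. Therefore

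$$y(p)\le y(p')\quad\text{at }x.\tag{4.1}$$

**Lemma 4.5.** *Suppose that, at every $x\notin U$, the element $g$ is certain, and positive modulo null elements. Then $\{x\notin U:g\text{ is not null at }x\}$ is compact, and $g$ is visible at each of its points.*

*Proof.* Choose witnesses $p_F,q_F$ for the finitely many faces involved. Put $a=\bigwedge y(p_F)$ and $b=\bigwedge y(q_F)$. By (2.3), $0\le a+b\le\omega_U$. Hence $a$ is compact modulo $\omega_U$, and $K=\{x\notin U:a\not\le\omega_x\}$ is compact.

Let $x\notin U$ and $F=F_x$. Choose $f\in F$ with $g+\gamma(f)\ge0$, so that $p_F+f\in M$. By (4.1), $a$ and $t=y(p_F+f)$ agree at $x$. If $x\notin K$, then $p_F+f\in F$ and $g$ is null. If $x\in K$, then $y(q_F)+t\le\omega_x$ shows that $g$ is visible. ∎

The next lemma splits off small real-valued summands.

**Lemma 4.6.** *Consider finitely many pairs $(g,K)$, with $K$ compact and $g\ge0$ visible on $K$. There are finitely many open sets $U_\alpha$, positive homomorphisms $\lambda_\alpha\colon\Gamma\to\mathbb R$, and an extension $j\colon\Gamma\to\Gamma_1$ with rays $\theta_\alpha$, such that:*

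*(i) $\lambda_\alpha$ vanishes on every element that is null at some point of $U_\alpha$;*

*(ii) for each pair and each $x\in K$ there is $\alpha$ with $x\in U_\alpha$ and $\lambda_\alpha(g)>0$;*

*(iii) $j-\sum_\alpha\lambda_\alpha\theta_\alpha$ is positive;*

*(iv) $\theta_\alpha$ has a lower value whose support contains $U_\alpha$.*

*Proof.* Fix a pair and $x\in K$. Let $-Lg\le\gamma(q)$ with $y(q)+t\le\omega_x$ and $x\in\operatorname{supp}t$. If $Nq+f\in M$ for some $N\ge1$ and $f\in F_x$, then $Nt\le\omega_x$, which is false. By Farkas' lemma there is an additive $\mu\colon\mathbb N^k\to\mathbb Z$ with $\mu(M)\ge0$, $\mu(F_x)=0$ and $\mu(q)<0$.

The function $g'\mapsto\inf\{\mu(n)/l:lg'\le\gamma(n)\}$ is finite and sublinear. It dominates a homomorphism $\lambda$, which is positive and satisfies $\lambda(\gamma(n))\le\mu(n)$ and $\lambda(g)>0$. The set $\{x':F_{x'}\subset F_x\}$ is the intersection of the sets $\operatorname{supp}y(m)$ over the generators $m\notin F_x$. Choose a neighbourhood of $x$ compactly contained in it. By compactness, finitely many such choices $(\mu_\alpha,\lambda_\alpha,U_\alpha)$ satisfy (i) and (ii).

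By (2.2) there are $t_\alpha\ll t'_\alpha$ with $U_\alpha\subset\operatorname{supp}t_\alpha$ and $\sum_\alpha\mu_\alpha(m)t_\alpha'\le y(m)$ for all generators $m$ of $M$. Choose $b_\alpha$ with $t_\alpha+b_\alpha\le0\le t'_\alpha+b_\alpha$.

Give $\Gamma_1=\Gamma\oplus\bigoplus\mathbb R\theta_\alpha$ the product order, and put $j=(\mathrm{id},(\lambda_\alpha))$. Use the labels $(\gamma_i,(\mu_\alpha(e_i)))$, $\theta_\alpha$ and $-\theta_\alpha$, with values $y_i$, $\infty u$ and $b_\alpha$. The relations are finitely generated. Their values are positive because $y(m)+\sum\mu_\alpha(m)b_\alpha\ge0$ for $m\in M$. ∎

The following lemma replaces finitely many open regions by compactly contained ones. It is needed because compact subsets of $X$ need not have compact intersections.

**Lemma 4.7.** *Let $(F_\beta,W_\beta)_{\beta\in\mathfrak B}$ be finitely many faces and open sets such that every $x$ lies in some $W_\beta$ with $F_\beta=F_x$. There are an extension and open sets $V_\beta\Subset W_\beta$ covering $X$ with the following property. Let $\mathcal V\subset\mathfrak B$, $V=\bigcup_{\beta\notin\mathcal V}V_\beta$ and $g\in\Gamma$.*

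*(i) If $g$ is null at $F_\beta$ for all $\beta\in\mathcal V$, then $g\lhd\omega_V$.*

*(ii) If $g$ is certain at $F_\beta$ for all $\beta\in\mathcal V$, then $g\lhd a$ and $-g\lhd b$ with $a+b\le\omega_V$.*

*Proof.* The case $\mathcal V=\emptyset$ is trivial. Let $f_\beta$ be the sum of the generators of $F_\beta$. For each $\mathcal V\ne\emptyset$, adjoin an element $\tau_{\mathcal V}$. Declare $g\le l\tau_{\mathcal V}$ whenever $g\le l\gamma(f_\beta)$ for all $\beta\in\mathcal V$. Also choose a finite symmetric set generating the elements certain at all these faces, modulo those null at all of them.

List the elements $\tau_{\mathcal V}$ and these generators as $\delta_j$, with associated sets $\mathcal V_j$. For $\beta\in\mathcal V_j$, put $p_{j\beta}=f_\beta$ if $\delta_j=\tau_{\mathcal V_j}$. Otherwise let $\delta_j\le\gamma(p_{j\beta})$ be part of a witness of certainty at $F_\beta$. A relation $\gamma(n)+\sum l_j\delta_j\ge0$ implies
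$$n+\sum_jl_jp_{j\beta_j}\in M\quad\text{for all choices }\beta_j\in\mathcal V_j.$$
These conditions define a finitely generated monoid $M'$.

Put $v_j=\bigwedge_\beta y(p_{j\beta})$, and let $\omega_j$ be the idempotent of $\bigcup_{\beta\notin\mathcal V_j}W_\beta$. We claim that $y(n)+\sum l_j(v_j+\omega_j)\ge0$ on $M'$. By (2.3), it suffices to check this at points $x$ with $\omega_j\le\omega_x$ whenever $l_j>0$. Choose $\beta$ with $x\in W_\beta$ and $F_\beta=F_x$. For all such $j$ we have $\beta\in\mathcal V_j$, and $v_j=y(p_{j\beta})$ at $x$ by (4.1). The claim follows.

Likewise, $v_j\le\omega_j$ if $\delta_j=\tau_{\mathcal V_j}$, and $v_j+v_{j'}\le\omega_j$ if $\delta_{j'}$ is the negative of $\delta_j$ in the same generating set. Label $\delta_j$ with a large enough $a_j\ll v_j+\omega_j$, and apply Lemma 4.2. The corresponding elements $a_j$ and $a_j+a_{j'}$ are way below $\omega_j$. So (i) and (ii) hold for large enough $V_\beta\Subset W_\beta$. ∎

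**Proposition 4.8.** *Suppose that $\sigma\lhd a$ and $-\sigma\lhd b$ with $a+b\le\omega_U$, and let $U\Subset\operatorname{supp}r$. Then in some extension we have $\sigma\lhd a'$ and $-\sigma\lhd b'$ with $a'+b'\le r$.*

*Proof.* Choose $t'\ll t$ with $3t\le r$ and $U\subset\operatorname{supp}t'$. Let $\sigma\le\gamma(p)$ and $-\sigma\le\gamma(q)$ be witnesses, and put $m=p+q\in M$. After shrinking the values, $y(m)\le Kt'$ for some $K\ge1$. Put $P_k=\{n:k\sigma+\gamma(n)\ge0\}$. For $k>0$, the sets $P_k+kp$ and $P_{-k}+kq$ are ideals of $M$. So each $P_k$ is a finitely generated $M$-module.

Let $\mu$ run through finitely many integral functionals that define the normalization $\bar M$ inside $\mathbb ZM$. Since $ln+kn'\in M$ for $n\in P_k$ and $n'\in P_{-l}$, there is $c_\mu\in[-\mu(q),\mu(p)]$ with $\mu(n)+kc_\mu\ge0$ for all $k\in\mathbb Z$ and $n\in P_k$. Choose rationals $c^-_\mu\le c_\mu\le c^+_\mu$ with $c_\mu^+-c_\mu^-\le\mu(m)/K$.

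The module $\bar M\cap(M-\mathbb Nm)$ is finitely generated. So adding $l_0m$ moves it into $M$, for some $l_0$. Put $k_0=2K(l_0+1)$. For $k>k_0$, enlarge $P_{\pm k}$ to
$$P_k'=\{n:n+kp\in M,\ \mu(n)+kc_\mu^+\ge0\ \forall\mu\},\qquad P'_{-k}=\{n:n+kq\in M,\ \mu(n)-kc^-_\mu\ge0\ \forall\mu\}.$$
Put $P'_k=P_k$ for $|k|\le k_0$. There is a finite set $\mathcal G$ of pairs $(k,n)$ with $k\ne0$ and $n\in P_k'$, containing $(1,q)$ and $(-1,p)$, such that every such pair is a sum of an element of $M$ and of elements of $\mathcal G$ of the same sign.

We claim that $\mathcal S=\{(k,y(n)+|k|t'):(k,n)\in\mathcal G\}$ is consistent. Let $(0,n)=\sum(k_i,n_i)$ with terms in $\mathcal G$, and put $R=\sum|k_i|$. If all $|k_i|\le k_0$, then $n\in M$. Otherwise $R>k_0$, $n+\frac R2m\in M$ and $n+\lceil R/2K\rceil m\in\bar M$. Hence $n+(\lceil R/2K\rceil+l_0)m\in M$, and so $y(n)+Rt'\ge0$. This proves the claim.

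Let $a_0,b_0$ be given by Proposition 3.5 for $\mathcal S$ and $t$. Label $\sigma$ and $-\sigma$ with $a'=a_0+t'$ and $b'=b_0+t'$. Every relation lies in the monoid generated by $M$, $\mathcal G$ and the trivial relation $\sigma+(-\sigma)\ge0$. All of these have positive values, so Lemma 4.2 applies. ∎

## 5. Indices and amalgamated free products

**Definition 5.1.** An *index* on a unital C\*-algebra $A$, with values in $(\Gamma,u)$, is a map $\iota$ defined on the self-adjoint matrices over $A$ such that:

- $\iota(h)+\iota(-h)\le nu$ for $h\in M_n(A)$;
- $mu\le\sum\iota(h_i)$ whenever $m\ge0$ and $m[1]\le\sum[(h_i)_+]$ in $\mathrm{Cu}(A)$.

**5.2.** We have $n[1]\le[h_+]+[(\epsilon-h)_+]$ for $\epsilon>0$. It follows that
$$\sum[(h_i)_+]+m[1]\le\sum[(h'_j)_+]+l[1]\ \Longrightarrow\ \sum\iota(h_i-\epsilon)+mu\le\sum\iota(h_j')+lu.\tag{5.1}$$

Suppose that $\Gamma$ is valued and $x\in X$. By (5.1), the elements $b\ge0$ with $\iota(b-\epsilon)$ null at $x$ for all $\epsilon>0$ are the positive part of an ideal $N_x$. Implication (5.1) holds for inequalities in $\mathrm{Cu}(A/N_x)$, modulo null elements. In particular, for $h$ invertible modulo $N_x$, the class of $\iota(h)$ modulo null elements is an additive function of $[h_+]\in K_0(A/N_x)$.

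A real-valued index $\lambda$ gives a functional $d([b])=\sup_\epsilon\lambda(b-\epsilon)$ on $\mathrm{Cu}(A)$. We write $R_\lambda$ for the quotient of $A$ on which $d$ is faithful. If $h$ is invertible over $R_\lambda$, then $\lambda(h)=d(h_+)$. Conversely, a finite functional $d$ gives the index $h\mapsto d(h_+)$.

All free products below are full and unital. We use two published facts about unital inclusions $C\subset A$ and $C\subset E$.

- States on $A$ and $E$ that agree on $C$ have a common extension to $A*_CE$ [DK19].
- If the algebras are separable and $C$ is nuclear, then $K_0(A)\oplus K_0(E)\to K_0(A*_CE)\to K_1(C)$ is exact. This is part of Thomsen's six-term sequence in $E$-theory [Tho03].

**Lemma 5.3.** *Let $C\subset E$, and let $C\to A$ be a unital homomorphism. Let $a$ and $e$ be positive matrices over $A$ and $E$ with $m[1]\le[a]+[e]$ in $\mathrm{Cu}(A*_CE)$. Then there are $m_A,m_E\ge0$ and a self-adjoint $H\in M_k(C)$, where $k=m+m_A+m_E$, such that*
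$$k[1]\le m_A[1]+[a]+[H_+]\ \text{ in }\mathrm{Cu}(A),\qquad k[1]\le m_E[1]+[e]+[H_-]\ \text{ in }\mathrm{Cu}(E).$$

*Proof.* We may assume $C\subset A$. Indeed, replace $A$ by $A\oplus C$, add copies of $(0,1)$ to $a$, and project back to $A$ at the end.

There are matrices $x_1,x_2$ over the algebraic free product such that $x_1^*ax_1+x_2^*ex_2$ is an invertible $m\times m$ matrix. We use Higman's linearization trick. Starting from vectors $\xi=(\zeta_1,\dots,\zeta_m)$, compute the coordinates of $x_1\xi$ and $x_2\xi$ through auxiliary vectors $\zeta_{m+1},\dots,\zeta_k$. Each of these is defined as a combination of earlier ones, with coefficients all in $A$ ($m_A$ times) or all in $E$ ($m_E$ times).

Let $T_A$ be the matrix over $A$ whose rows express the $m_A$ defining equations and the equation $a^{1/2}x_1\xi=0$. Define $T_E$ likewise. Put $\alpha=T_A^*T_A$ and $\beta=T_E^*T_E$. Then $[\alpha]\le m_A[1]+[a]$ and $[\beta]\le m_E[1]+[e]$. In every representation of $A*_CE$, the kernels of $\alpha$ and $\beta$ meet trivially.

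Consider the restrictions to $M_k(C)$ of the states of $M_k(A)$ that vanish on $\alpha$, and of the states of $M_k(E)$ that vanish on $\beta$. These two compact convex sets are disjoint, by the extension property for states. So some self-adjoint $H\in M_k(C)$ is strictly positive on the first and strictly negative on the second. For large $L$, both $L\alpha+H$ and $L\beta-H$ are positive and invertible. This gives the two inequalities. ∎

**Proposition 5.4.** *Let $\iota$ be an index on $A$, let $C\subset E$ and $C\to M_N(A)$, and define $B$ by $M_N(B)=M_N(A)*_CE$. Let $p_i\in E$ be finitely many projections (possibly none), and let $g_i\in\Gamma$. Assume that, for self-adjoint matrices $H_j$ over $C$,*
$$l[1]\le\sum[(H_j)_+]+\sum k_i[p_i]\ \text{ in }\mathrm{Cu}(E)\ \Longrightarrow\ lNu\le\sum\iota(H_j)+\sum k_ig_i.\tag{5.2}$$
*Then there are a cofinal order-embedding $\Gamma\subset\Gamma'$ and an index $\iota'$ on $B$, with values in $\Gamma'$, such that $\iota'(2p_i-1)\le g_i$ and $\iota(h-\epsilon)\le\iota'(h)\le\iota(h)$ for $h$ over $A$.*

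*Proof.* Adjoin symbols $\iota'(h)$ to $\Gamma$ freely. Impose the inequalities of Definition 5.1 and the two upper bounds in the statement. The lower bound is then automatic, and $\Gamma$ is cofinal.

Suppose that $g\in\Gamma$ lies in the new cone. Cancel the symbols in an expression for $g$, using $[h_+]+[h_-]\le n[1]$. We obtain an inequality
$$m[1]\le l[1]+\sum[(a_j)_+]+\sum k_i[p_i]\quad\text{in }\mathrm{Cu}(B),$$
with $a_j$ over $A$, such that $g\ge g':=(l-m)u+\sum\iota(a_j)+\sum k_ig_i$.

Add $(N-1)m[1]$ to both sides and apply Lemma 5.3 to $M_N(A)*_CE$. Apply $\iota$ to the first resulting inequality and (5.2) to the second, and add them. Since $\iota(H)+\iota(-H)\le kNu$, we get $g'\ge0$. ∎

**5.5.** We use three instances of this construction.

**(P)** Let $z\in A$ be a contraction. Take $E=C([0,1],M_2)$ and $C=\{f\in E:f(0)\text{ is diagonal}\}$. Map $C$ to $M_2(A)$ by $e_{ii}\mapsto e_{ii}$ and $se_{21}\mapsto ze_{21}$. Then $B$ is obtained by adjoining a universal unitary $w$ with $z=w|z|$. Put $\kappa=|z|$.

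**(O)** Let $a_1,a_2\in M_n(A)$ be self-adjoint with $\iota(a_1)+\iota(a_2)\le nu$, and put $f_i=(a_i)_+$. For large $L$, take $E=C([-L,L],M_2)$, and let $C$ consist of the functions $\operatorname{diag}(\phi_1(s_+),\phi_2(s_-))$. Map this function to $\operatorname{diag}(\phi_1(f_1),\phi_2(f_2))$. Then $B$ is obtained by adjoining a universal $n\times n$ unitary $w$ with $f_1w^*f_2=0$. Put $\kappa=f_1-w^*f_2w$.

**(F)** Let $g_0,\dots,g_r\ge0$ have sum $Nu$. Take $C=\mathbb C$ and $E=\mathbb C^{r+1}$, with minimal projections $p_i$.

**Lemma 5.6.** *Condition (5.2) holds in these three cases.*

*Proof.* Case (F) is immediate. In the other two cases the order of $\mathrm{Cu}(C)$ is determined by ranks in irreducible representations [APS11]. Put $H=\bigoplus H_j$, so that $H_+$ has rank at least $2l$ throughout $E$.

In case (P), this gives $[H_+]\ge j[e_{11}]+(2l-j)[e_{22}]$ in $\mathrm{Cu}(C)$ for some $j$. Hence $[H_+]\ge2l[1]$ in $\mathrm{Cu}(A)$.

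In case (O), let $r_1,r_2$ be the rank functions of the two components of $H_+$. Put $j=r_1(0)+r_2(0)-2l\ge0$. For small $\delta$ we have $r_i+j\ge r_i(0)+j1_{[0,\delta)}$. Hence, in $\mathrm{Cu}(A)$,
$$[H_+]+2jn[1]\ge(2l+j)n[1]+j\big([(\delta-f_1)_+]+[(\delta-f_2)_+]\big).$$
Now use (5.1) and $\iota(\frac\delta2-f_i)\ge nu-\iota(a_i)$. ∎

**Corollary 5.7.** *Let $R$ be separable and unital, with a faithful finite functional $d$ on $\mathrm{Cu}(R)$. Then $R$ embeds unitally in a separable, simple, infinite-dimensional C\*-algebra $D$ to which $d$ extends.*

*Proof.* First tensor with a UHF-algebra. Let $a\ge0$ with $d(a)>0$. Choose $\delta$ and $n$ with $n\,d((a-\delta)_+)\ge d(1)$, and apply (O) to $e_{11}$ and $(\delta-a)^{\oplus n}$. This makes $a$ full. The functional extends, because the cofinal order-embedding $\mathbb R\subset\Gamma'$ has a positive retraction.

Repeat this countably many times and pass to the limit. In the limit every element with $d(a)>0$ is full. Divide by the kernel of $d$. ∎

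## 6. Homotopies of representations

**6.1.** Let $\mathbb F_k$ be the universal unital C\*-algebra generated by $k$ self-adjoint contractions. We identify its homomorphisms with tuples, and use the norm topology on tuples. Representations act on a separable Hilbert space and are taken with infinite multiplicity.

A *neighbourhood* of a quotient $Q$ of $\mathbb F_k$ is the class of homomorphisms $\pi$ with $\|\pi(b)\|<\|b\|_Q+\delta$ for all $b$ in some finite set. Let $R$ be a quotient of $Q$. We say that $Q$ *contracts to* $R$ if every neighbourhood of $Q$ contains a path from a faithful representation of $R$ to a faithful representation of $Q$. By Voiculescu's theorem and the connectedness of the unitary group, the choice of these representations is irrelevant.

Write $\bigvee Q_i$ for the image of $\mathbb F_k$ in $\prod Q_i$. Taking direct sums shows that contraction is compatible with finite $\bigvee$. It also shows that, if $Q$ contracts to $R$, then $Q$ contracts to every intermediate quotient.

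**Lemma 6.2.** *Let $Q$ contract to $R$, and let $R\subset D$ with $D$ separable, unital, simple and infinite-dimensional. Let $h$ be a self-adjoint matrix that is invertible over $R$ but not over $Q$, and let $\epsilon>0$. Then every neighbourhood of $Q$ contains a path $\rho_t\colon\mathbb F_k\to D$, starting at the quotient map onto $R$, such that every $\rho_t(h)$ is invertible and $\rho_1(h)$ has spectrum in $(-\epsilon,\epsilon)$.*

Here and below, "has spectrum in" means that the spectrum meets the given set.

*Proof.* It is enough to reach spectrum in $(-\frac\epsilon2,\frac\epsilon2)$, and to stop the path when the distance from $0$ to the spectrum is first at most $\frac\epsilon2$.

Represent $D$ irreducibly on $\mathcal H$. Choose a polygonal path of tuples $a_0,\dots,a_m$ in the neighbourhood, from the generators of $R\subset D$ to a faithful representation of $Q$. Choose finite rank positive contractions $f_1,\dots,f_m$ from a quasicentral approximate unit, with $f_if_{i+1}=f_{i+1}$. Put
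$$a_j'=a_0+\sum_{i\le j}f_i^{1/2}(a_i-a_{i-1})f_i^{1/2}.$$
If the $f_i$ were central, each irreducible representation would send a point of the polygon $a'$ to the image of a point of the polygon $a$. Hence, for sufficiently central and sufficiently large $f_i$, the polygon $s\mapsto a'(s)$ stays in the neighbourhood, and $h(a'_m)$ has spectrum in $(-\frac\epsilon2,\frac\epsilon2)$. A small truncation makes its entries contractions. Note that $a'(s)-a_0$ is compact.

Let $\varphi$ be the state given by a unit vector $\xi\in\mathcal H$. By excision [AAP86], a norm ultrapower of $D$ contains a positive element $e$ of norm one with $ebe=\varphi(b)e^2$ for all $b\in D$. The assignment $\phi\otimes\langle\,\cdot\,,c\xi\rangle b\xi\mapsto b\phi(e)c^*$, together with the identity on $D$, defines a homomorphism from $D+C_0((0,1],\mathcal K(\mathcal H))$ to the ultrapower. Evaluation at $1$ factors through its image, since $1\in\operatorname{sp}(e)$.

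Apply this homomorphism to the path of tuples $t\mapsto(s\mapsto a'(st))$. Lift the result to paths in $D$ starting at $a_0$, and take a sufficiently good coordinate. ∎

In cases (P) and (O), put $E_\Lambda=C(\Lambda,M_2)$ for a compact subset $\Lambda$ of the interval. We say that $\Lambda$ *matches* a homomorphism $\pi$ of $\mathbb F_k$ if $C\to E_\Lambda$ and $\pi|_C$ have the same kernel.

**Lemma 6.3.** *Let $\Lambda$ match $Q$, and put $M_N(Q')=M_N(Q)*_CE_\Lambda$. Let $R'$ be a quotient of $Q'$, and let $R$ be the image of $Q$ in it. Suppose that there are paths $\pi_t$ from a faithful representation of $R$ to one of $Q$, together with Hausdorff continuous paths $\Lambda_t$ from $\operatorname{sp}_{R'}(\kappa)$ to $\Lambda$, such that $\Lambda_t$ matches $\pi_t$. Suppose that these can be taken in arbitrarily small neighbourhoods of $Q$ and $\Lambda$. Then $Q'$ contracts to $R'$.*

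*Proof.* Consider pairs $(\pi,e)$ of representations of $M_N(\mathbb F_k)$ and $E$ that almost agree on $C$. Read off the new generator $w$ from $e(e_{21})$. By universality, the resulting tuple lies in a prescribed neighbourhood of $Q'$ once the error is small, $\pi$ is near $Q$, and $e$ is supported near $\Lambda$.

Let $v$ be a unitary that almost commutes with $\pi(C)$, and write $[v]$ for the infinite multiple of $(\pi,vev^*)$. The usual rotation joins $v\oplus v^*$ to $1$ through unitaries that almost commute with $C$. So there are paths of pairs with small error
$$[1]\ \sim\ [v]\oplus[v^*]\ \cong\ [v]\oplus[v]\oplus[v^*]\ \sim\ [v]\oplus[1].$$
By symmetry $[v]\sim[1]\oplus[v]$, and hence $[1]\sim[v]$.

By Voiculescu's theorem there are faithful representations $e_t$ of $E_{\Lambda_t}$ that almost agree with $\pi_t$ on $C$. We may take the end pairs to come from faithful representations of $R'$ and $Q'$. For nearby $s,t$ we have $e_s\approx ve_tv^*$ for some unitary $v$. This $v$ almost commutes with $\pi_t(C)$, because $\pi_s\approx\pi_t$. Thus $(\pi_s,e_s)\sim(\pi_t,ve_tv^*)\sim(\pi_t,e_t)$. ∎

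## 7. Configurations

**Definition 7.1.** A *configuration* on $\mathbb F_k$ consists of a valued group $\Gamma$, an index $\iota$ on $\mathbb F_k$ with values in $\Gamma$, and quotients $(Q_x)_{x\in X}$ of $\mathbb F_k$, only finitely many of them distinct, such that:

- **(C1)** The kernel of $\mathbb F_k\to Q_x$ lies in $N_x$. If $h$ is invertible over $Q_x$, then $\iota(h)$ is certain at $x$.
- **(C2)** There are finitely many *test pairs* $(g,K)$, including $(u,X)$, with $K$ compact and $g\ge0$ visible on $K$, having the following property. Suppose that $\lambda\colon\Gamma\to\mathbb R$ is positive, vanishes on the elements null at $x$, and satisfies $\lambda(g)>0$ for all test pairs with $x\in K$. Then $Q_x$ contracts to $R_{\lambda\iota}$.

Such a $\lambda$ is called *admissible at $x$*. One exists by Lemma 4.6.

A *norm condition* is a requirement that $\|b\|_{Q_x}<\delta$ for all $x$. A *record* is a triple $(h,\epsilon,y)$, where $h$ is a self-adjoint matrix over $\mathbb F_k$, $\epsilon>0$ and $y\in S^\sim$. It is *secured* if there are $\gamma\in\Gamma$, an open set $Z$ and a compact set $K\supset Z$ such that:

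- **(R1)** $\iota(h-\epsilon)\le\gamma\lhd y$, and $\gamma-\iota(h-\epsilon)$ is visible on $K$.
- **(R2)** For $x\notin Z$, the matrix $h$ is invertible over $Q_x$, and $\iota(h)\le\gamma$ modulo elements null at $x$.

Thus a secured upper bound has room to spare on $Z$, and is protected by a spectral gap off $Z$. All these notions pass to extensions of $\Gamma$.

**Proposition 7.2.** *Consider a configuration with finitely many secured records and norm conditions. Let $h\in M_n(\mathbb F_k)$ be self-adjoint and $\epsilon>0$. There is a configuration on $\mathbb F_k$ that retains these records and conditions, and secures records $(h,\epsilon,y_+)$ and $(-h,\epsilon,y_-)$ with $y_++y_-\le nu$.*

*Proof.* **Step 1: finitely many regions.** Apply Lemma 4.6 to the test pairs and to the pairs in (R1). The *type* of $x$ consists of its face in $\Gamma_1$, the algebra $Q_x$, and the list of those sets $U_\alpha$ and $Z$ that contain $x$. There is a finite set $\mathfrak B$ of types. For $\beta\in\mathfrak B$, write $F_\beta$ and $Q_\beta$ for its face and algebra. Let $W_\beta$ be the intersection of the sets in its list, and let $\lambda_\beta$ be the sum of the corresponding $\lambda_\alpha$. By (C2), $Q_\beta$ contracts to $R_\beta:=R_{\lambda_\beta\iota}$.

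Apply Lemma 4.7 to get $V_\beta\Subset W_\beta$. By Lemma 4.3(iii), we can add rays $\theta_\beta\lhd\omega_{W_\beta}$, dominated by $\theta_\alpha/|\mathfrak B|$ for all $\alpha$ in the list, with lower values $t_\beta$ such that $V_\beta\Subset\operatorname{supp}t_\beta$. For the resulting extension $j$ of $\Gamma$,
$$j-\sum_\beta\lambda_\beta\theta_\beta\ \text{ is positive.}\tag{7.1}$$

Put $P_x=\bigvee\{Q_\beta:x\in V_\beta\}$. By Lemma 4.7, the index $j\iota$ and the algebras $P_x$ satisfy (C1). Moreover,
$$R_\beta\text{ is a quotient of }P_x\text{ whenever }x\in W_\beta.\tag{7.2}$$
Indeed, let $b\ge0$ vanish in $P_x$. Then $j\iota(b-\delta)$ is null at $x$ and dominates $\lambda_\alpha\iota(b-\delta)\theta_\alpha$. If $x\in U_\alpha$, then $\theta_\alpha$ is visible at $x$, so its coefficient is zero.

**Step 2: inserting homotopies.** Embed $R_\beta$ in $(D_\beta,d_\beta)$ as in Corollary 5.7. If $h$ is invertible over $R_\beta$ but not over $Q_\beta$, choose a path $\rho_{\beta,t}$ by Lemma 6.2, and a small $\eta_\beta\in(0,\frac12)$. Otherwise take the constant path and $\eta_\beta=0$. Choose the paths so that they satisfy the norm conditions, and so that each recorded matrix that is invertible over $Q_\beta$ remains invertible along them. Put
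$$\lambda'_\beta(a)=(1-\eta_\beta)\lambda_\beta\iota(a)+\eta_\beta d_\beta(\rho_{\beta,1}(a)_+),\qquad\iota'=j\iota+\sum_\beta(\lambda_\beta'-\lambda_\beta\iota)\theta_\beta.$$
By (7.1), $\iota'$ is an index. Let $Q_x'$ be the image of $\mathbb F_k$ in
$$P_x\oplus\bigoplus_{\beta\,:\,x\in W_\beta}C([0,1],D_\beta).$$

If $a$ is invertible along $\rho_\beta$, then $\lambda_\beta'(a)=\lambda_\beta\iota(a)$. If $x\notin W_\beta$, then $\theta_\beta$ is null at $x$. Hence
$$\iota'(a)-j\iota(a)\text{ is null at }x\text{ whenever }a\text{ is invertible over }Q_x'.\tag{7.3}$$
This gives (C1).

For (C2), use the test pairs $(\theta_\beta,K_\beta)$ with $V_\beta\subset K_\beta\subset\operatorname{supp}t_\beta$. Retracting the paths and using (7.2), we see that $Q'_x$ contracts to $P_x$. So it contracts to $\bigvee\{R_\beta:x\in V_\beta\}$. For admissible $\lambda$, this last algebra is a quotient of $R_{\lambda\iota'}$, because $\iota'\ge\frac12(\lambda_\beta\iota)\theta_\beta$. Thus (C2) holds.

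**Step 3: the old records.** Let $(h',\epsilon',y)$ be secured by $\gamma,Z,K$, and put $e=\gamma-\iota(h'-\epsilon')$. We claim that
$$\lambda_\beta(\gamma)-\lambda'_\beta(h'-\epsilon')\ge\tfrac12\lambda_\beta(e)\quad\text{for all }\beta.$$
If $Z$ is in the list of $\beta$, then $\lambda_\beta(e)>0$, and the claim holds for small $\eta_\beta$. Otherwise $h'$ is invertible along $\rho_\beta$, and (R2) gives $d_\beta(\rho_{\beta,1}(h'-\epsilon')_+)\le\lambda_\beta\iota(h')\le\lambda_\beta(\gamma)$. The claim follows again.

By (7.1), the element $e'=j\gamma-\iota'(h'-\epsilon')$ satisfies $e'\ge0$ and $2e'\ge je$. So (R1) persists. If $x\notin Z$ and $x\in W_\beta$, then $Z$ is not in the list of $\beta$. So (R2) persists by (7.3).

**Step 4: the new records.** The matrix $h$ is invertible along every nonconstant path, so $\sigma:=\iota'(h)=j\iota(h)$. Let $\mathfrak B_0$ consist of the types for which $h$ is not invertible over $Q_\beta$, and put $Z_0=\bigcup_{\beta\in\mathfrak B_0}V_\beta$. By (7.2), $h$ is invertible over $Q_x'$ for $x\notin Z_0$. By Lemma 4.7, the hypothesis of Proposition 4.8 holds for $\sigma$ and $Z_0$.

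For $\beta\in\mathfrak B_0$, the matrix $\rho_{\beta,1}(h)$ has spectrum in $(-\epsilon,\epsilon)$. Hence $\lambda'_\beta(h-\epsilon)+\lambda_\beta'(-h-\epsilon)<n\lambda_\beta(u)$. Put $\sigma_+=\sigma$ and $\sigma_-=nu-\sigma$. It follows that there are $c>0$ and a partition $\mathfrak B_0=\mathfrak B_+\sqcup\mathfrak B_-$ with
$$\sigma_\pm-\iota'(\pm h-\epsilon)\ge2c\sum_{\beta\in\mathfrak B_\pm}\theta_\beta.$$

For $\beta\in\mathfrak B_0$, choose $V_\beta\Subset V_\beta'\Subset\operatorname{supp}t_\beta$. By Lemma 4.3(iii), add a ray $\tau_\beta\le c\theta_\beta$ with $\tau_\beta\lhd\omega_{V'_\beta}$ and with a lower value $t'_\beta$ such that $V_\beta\Subset\operatorname{supp}t_\beta'$. Choose $r$ with $3r\le\sum t_\beta'$ and $Z_0\Subset\operatorname{supp}r$. Add a ray $\nu\lhd r$ that is visible on a compact set containing $Z_0$. By Proposition 4.8, we may assume that $\sigma\lhd a$ and $-\sigma\lhd b$ with $a+b\le r$. Put
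$$\gamma_\pm=\sigma_\pm-\sum_{\beta\in\mathfrak B_\pm}\tau_\beta+\nu,\qquad Z_\pm=Z_0\cup\bigcup_{\beta\in\mathfrak B_\pm}V'_\beta.$$

Adding up the bounds gives $\gamma_\pm\lhd y_\pm$ with $y_++y_-\le nu$. We have $\gamma_\pm-\iota'(\pm h-\epsilon)\ge\nu+c\sum_{\mathfrak B_\pm}\theta_\beta$, which is visible on a compact set containing $Z_\pm$. Finally, $\iota'(\pm h)\le\sigma_\pm$, and the $\tau_\beta$ with $\beta\in\mathfrak B_\pm$ are null off $Z_\pm$. So both records are secured. ∎

**Proposition 7.3.** *Consider a configuration on $\mathbb F_k$. In each of the following cases there is a configuration $(\iota',Q'_x)$ on some $\mathbb F_{k'}\supset\mathbb F_k$ that retains all secured records and norm conditions, and has the stated property.*

**(P)** *Given a contraction $z\in\mathbb F_k$, some $w$ is unitary and satisfies $z=w|z|$ in every $Q_x'$.*

**(O)** *Given secured records $(h_i,\epsilon_i,y_i)$, $i=1,2$, of size $n$ with $y_1+y_2\le nu$, some matrix $w$ is unitary and satisfies $(h_1-\epsilon_1)_+w^*(h_2-\epsilon_2)_+=0$ over every $Q'_x$.*

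**(F)** *Given $s'\ll s\le nu$ in $S$, there are a self-adjoint $n\times n$ matrix $h$ and $c$ with $s'+c\le0$ such that $(h-\frac32,1,s)$ and $(\frac72-h,\frac34,nu+c)$ are secured.*

*Proof.* In each case we apply Proposition 5.4 to $A=\mathbb F_k$. The group $\Gamma'$ is valued, with the labels of $\Gamma$. The new generators of $\mathbb F_{k'}$ are the real and imaginary parts of the entries of $w$, or of $h/5$. Pull the index back to $\mathbb F_{k'}$, and raise its values on $\mathbb F_k$ to those of $\iota$. The result $\iota'$ is an index extending $\iota$, and $\mathbb F_{k'}/N_x$ is a quotient of $B$.

We will put $M_N(Q'_x)=M_N(Q_x)*_CE_x$ for a suitable $E_x$. Then $Q_x$ maps to $Q'_x$, so records and norm conditions persist. We keep all the old test pairs.

*Cases (P) and (O): common part.* Here $E_x=E_\Lambda$ for a set $\Lambda$ matching $Q_x$. The image $\bar C$ of $C$ in $E_\Lambda$ has $K_1(\bar C)=0$. The map $K_0(\bar C)\to K_0(E_\Lambda)$ is onto, because $\bar C$ contains $e_{11}$ and a rank one projection over each clopen subset of $\Lambda$ avoiding $0$. By Thomsen's sequence, $K_0(Q_x)\to K_0(Q'_x)$ is onto. By 5.2, (C1) follows once we know that the spectrum of $\kappa$ modulo $N_x$ lies in $\Lambda$.

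For (C2), let $\lambda$ be admissible at $x$. Put $R'=R_{\lambda\iota'}$, with faithful functional $d$. The image $R$ of $\mathbb F_k$ in $R'$ is joined to $Q_x$ by paths $\pi_s$ in arbitrarily small neighbourhoods. Replace $\pi_t$ by the direct sum of the $\pi_s$ for $s$ running densely, and continuously in $t$, through $[\max(0,2t-1),\min(1,2t)]$. Then every $\pi_t$ weakly contains $R$. It remains to find sets $\Lambda_t$ as in Lemma 6.3.

*Case (P).* Take $\Lambda=\operatorname{sp}_{Q_x}|z|$ and $\Lambda_t=\operatorname{sp}|\pi_t(z)|$. These match provided that $z$ is never one-sidedly invertible without being invertible. That is true in $R$, because $d$ is faithful. It is also true at the first point of the original path where invertibility fails, since $z$ is then a limit of invertible elements. Hence it is true on the first half of the new path. One-sided invertibility over $Q_x$ persists in a neighbourhood, so the same argument applies to $Q_x$ itself. It therefore applies to the second half as well.

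*Case (O).* Let $\gamma_i,Z_i,K_i$ secure the two records, and put $f_i=(h_i-\epsilon_i)_+$. By Lemma 4.3(i), we may assume $\gamma_1+\gamma_2\le nu$. Then
$$g=nu-\iota(h_1-\epsilon_1)-\iota(h_2-\epsilon_2)$$
is positive, so construction (O) applies. Moreover, $g$ is visible on $K_1\cup K_2$.

Off $Z_1\cup Z_2$, the element $g_0=nu-\iota(h_1)-\iota(h_2)\le g$ is certain, and positive modulo null elements. Let $K_0$ be the compact set given by Lemma 4.5, and put $K=K_0\cup K_1\cup K_2$. Add the test pair $(g,K)$.

If $x\in K$, define $\Lambda$ and $\Lambda_t$ as $\operatorname{sp}(f_1)\cup-\operatorname{sp}(f_2)$, computed in $Q_x$ and $\pi_t$ respectively. Since $\lambda(g)>0$, we have $d(f_1)+d(f_2)<nd(1)$. So $0$ lies in the spectra of $\kappa$, $f_1$ and $f_2$ in $R'$, and all requirements hold.

If $x\notin K$, then $h_1,h_2$ are invertible over $Q_x$ and along the path, and $g_0$ is null at $x$. Define $\Lambda$ and $\Lambda_t$ as
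$$\{(s-\epsilon_1)_+:0<s\in\operatorname{sp}(h_1)\}\cup\{-(s-\epsilon_2)_+:0<s\in\operatorname{sp}(h_2)\}.$$
We have $d((h_1)_+)+d((h_2)_+)=nd(1)$. Hence $h_1$ has negative spectrum exactly when $h_2$ has positive spectrum, and vice versa. This holds in $R$, and therefore along the path. So the sets match.

If $0\notin\Lambda$, then modulo the kernel of $Q_x$ the kernel projection of $\kappa$ has class $n[1]-[(h_1)_+]-[(h_2)_+]$. It therefore lies in $N_x$, as required for (C1). The same computation shows that $\kappa$ is invertible over $R'$ if $0\notin\Lambda_0$. Conversely, suppose that $\kappa$ is invertible over $R'$. Then $0$ is not an accumulation point of $\operatorname{sp}(f_i)$, and $d(f_i)=d((h_i)_+)$. By faithfulness, $0\notin\Lambda_0$. Thus $\Lambda_0=\operatorname{sp}_{R'}(\kappa)$.

*Case (F).* Choose $s=r_0\gg\dots\gg r_{11}=s'$, and $\bar r_i$ with $r_{i+1}+\bar r_i\le0\le r_i+\bar r_i$. Then $\bar r_i\ll\bar r_{i+1}$. By Lemma 4.3(ii), we can add elements $nu=e_0\ge e_1\ge\dots\ge e_5\ge e_6=0$ with
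$$e_j\lhd r_{2j},\qquad-e_j\lhd\bar r_{2j}\qquad(1\le j\le5).$$
For $j=2,4$, the element $e_j$ is certain off $Z_j=\operatorname{supp}(r_{2j}+\bar r_{2j})$. Also $e_{j-1}-e_{j+1}$ has lower value $r_{2j-1}+\bar r_{2j+1}$, so it is visible on a compact set containing $Z_j$.

Apply construction (F) with $g_j=e_j-e_{j+1}$, and put $h=\sum jp_j$. Obtain $\Lambda_x$ from $[0,5]$ as follows. First remove $(j-1,j)$ for those $j\in\{2,4\}$ with $x\notin Z_j$. Each remaining component has a mass $e_i-e_j$, with $i,j$ even, which is certain at $x$. Then remove the components whose mass is null at $x$. Put $E_x=C(\Lambda_x)$. The spectrum of $h$ modulo $N_x$ lies in $\Lambda_x$, and (C1) follows from Thomsen's sequence.

Apply Lemma 4.5 to each mass $e_i-e_j$, off $Z_i\cup Z_j$, where $Z_0=Z_6=\emptyset$. Add the resulting test pairs. For admissible $\lambda$, the spectrum of $h$ in $R_{\lambda\iota'}$ then meets every component of $\Lambda_x$. So we can move the representation of $\mathbb F_k$ along its path with $h$ fixed, and afterwards move $h$ through operators with spectrum contained in $\Lambda_x$. This gives (C2).

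The first record is secured by $\gamma=e_1$ and $Z_2$. The second is secured by $\gamma=nu-e_5$ and $Z_4$, with $c=\bar r_{10}$. ∎

## 8. The characterization

**Theorem 8.1.** *A pair $(S,u)$ with $u\ne0$ is isomorphic to $(\mathrm{Cu}(A),[1])$ for a separable, unital, nowhere scattered C\*-algebra $A$ of stable rank one if and only if it satisfies (1)–(5) of Theorem A.*

*Proof.* Necessity follows from [RW10, APRT22, TV23] and Theorem 3.2.

For the converse, start with $\mathbb F_0=Q_x=\mathbb C$ and $\Gamma=\mathbb Z$, with labels $\pm1$ and values $\pm u$. Apply Propositions 7.2 and 7.3 in turn, with the usual bookkeeping, so that:

- Proposition 7.2 is applied to a dense set of self-adjoint matrices over $\bigcup\mathbb F_k$ and to all rational $\epsilon>0$;
- (P) is applied infinitely often to each member of a dense set of contractions;
- (O) is applied infinitely often to each eligible pair of records;
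- (F) is applied to all pairs $s'\ll s\le nu$ from a countable basis.

After each use of (P) or (O), retain the new relations as norm conditions, with tolerances tending to zero. Let $A$ be the separated completion of $\bigcup\mathbb F_k$ for an ultralimit of the seminorms $\max_x\|\cdot\|_{Q_x}$. By (P), every element of $A$ is a limit of products of a unitary and a positive element. So $A$ has stable rank one.

For a record $(h,\epsilon,y)$, say that $y$ *bounds* every class below $[(h-\epsilon)_+]$. If $y_i$ bounds $\xi_i\in\mathrm{Cu}(A)$, then
$$m[1]\le\sum\xi_i\ \Longrightarrow\ mu\le\sum y_i.\tag{8.1}$$
Indeed, the corresponding inequality for the records holds in every $Q_x$ at some late stage. By 5.2, $mu\le\sum y_i$ at every $x$, and (2.3) applies.

Let $a\in M_n(A)_+$ and $r>0$. Take the pair of records for a close approximation of $a-r$ and a small $\epsilon$. We get $y_r(a)$ and $y_r'(a)$, which bound $[(a-2r)_+]$ and $[(\frac r2-a)_+]$, with $y_r(a)+y_r'(a)\le nu$. Since $n[1]\le[(a-\frac r4)_+]+[(\frac r2-a)_+]$, (8.1) gives
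$$\sum[(a_i-\tfrac{r_i}4)_+]\le\sum[(b_j-2s_j)_+]\ \Longrightarrow\ \sum y_{r_i}(a_i)\ll\sum y_{s_j}(b_j).$$
Hence $d([a])=\sup_ky_{8^{-k}}(a)$ is well defined and additive. It preserves $\le$ and $\ll$, and satisfies $d([a])=\sup_\epsilon d([(a-\epsilon)_+])$ and $d([1])=u$. So it extends to a Cu-morphism $d\colon\mathrm{Cu}(A)\to S$.

Suppose that $d([a])\le d([b])$ with $a,b\in M_n(A)_+$, and let $r=8^{-k}$. Then $y_r(a)\le y_s(b)$ for some $s$, so $y_r(a)+y'_s(b)\le nu$. Step (O) was applied to the corresponding records with arbitrarily small tolerance. This gives $[(a-2r)_+]\le[b]$. Hence $d$ is an order-embedding.

Let $h$ come from (F) for $s'\ll s$, and put $a=(h-\frac52)_+$. By (8.1), $nu\le s+y_r'(a)$ for all $r$, so $d([a])\le s$. Also by (8.1), $0\le y_r(a)+c$ for small $r$, so $s'\le d([a])$. An order-embedding of Cu-semigroups whose image meets all such intervals is surjective. Thus $d$ is an isomorphism, and $A$ is nowhere scattered by 2.1. ∎

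**Question 8.2.** Can $A$ always be chosen nuclear? Which axioms should replace $(2,\omega)$-divisibility when elementary ideal-quotients are allowed?
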